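\documentclass[a4paper,11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=black]{hyperref}
\usepackage{esint}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Rn}{\mathbb{R}^n}
\newcommand{\Om}{\Omega}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\avg}[2]{\langle #1\rangle_{#2}}
\newcommand{\one}{\mathbf 1}

\title[Solenoidal fields on arbitrary open sets]{Density of smooth solenoidal fields in Sobolev spaces on arbitrary open sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Om\subset\Rn$, $n\ge2$, be an open set of finite measure and let $1<p<\infty$. We prove that every divergence-free vector field in $W^{1,p}_0(\Om)$ is a limit in $W^{1,p}$ of smooth divergence-free fields with compact support in $\Om$. Nothing is assumed about the boundary. This answers a question going back to the work of Heywood and of Ladyzhenskaya and Solonnikov in 1976, and it gives uniqueness for the Stokes problem on every bounded open set. For sets of infinite measure we characterize the fields that can be approximated. In particular, density holds on all open sets exactly when $p\le n/(n-1)$. The proof combines an atomic decomposition of the divergence with an oscillation estimate for the pressure across thin sets.
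\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $\Om$ be an open subset of $\Rn$, $n\ge2$, and let $1<p<\infty$. We write $W^{1,p}_0(\Om)$ for the closure of $C_c^\infty(\Om;\Rn)$ in the norm $\|u\|_{L^p}+\|\nabla u\|_{L^p}$, and we extend its elements by zero. Let $C^\infty_{c,\sigma}(\Om)$ be the space of divergence-free fields in $C_c^\infty(\Om;\Rn)$. There are two natural spaces of incompressible velocities which vanish on the boundary:
\[
V^p(\Om)=\overline{C^\infty_{c,\sigma}(\Om)}^{\,W^{1,p}},\qquad
\widehat V^p(\Om)=\{u\in W^{1,p}_0(\Om):\dv u=0\}.
\]
The first is contained in the second, and the question is whether
\begin{equation}\label{eq-main}
V^p(\Om)=\widehat V^p(\Om).
\end{equation}

This question arises from the Stokes problem
\begin{equation}\label{eq-Stokes}
\left\{\begin{array}{rcll}
-\Delta u+\nabla\pi&=&f&\text{in }\Om,\\
\dv u&=&0&\text{in }\Om,\\
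u&=&0&\text{on }\partial\Om.
\end{array}\right.
\end{equation}
The equation can be tested against $V^2(\Om)$, but a solution of finite energy is only known to lie in $\widehat V^2(\Om)$. On a bounded set, uniqueness for \eqref{eq-Stokes} is in fact equivalent to \eqref{eq-main} with $p=2$. The following is known in dimensions $n\ge3$; see \cite[Section III.4]{Ga} for the history.
\begin{enumerate}[{\rm (i)}]
\item The equality \eqref{eq-main} holds on bounded Lipschitz domains \cite{Te,LS,Bo}. More generally, it holds when the divergence has a bounded right inverse, as it does on bounded John domains \cite{ADM}.
\item For $p=2$ and $n\le3$, Wang and Yang \cite{WY} proved it for bounded domains whose boundary is locally a continuous graph.
\item Heywood \cite{He} discovered that it can fail on unbounded domains, because a field may carry flux from one outlet to another.
\end{enumerate}
In the plane one can use a stream function, and rougher sets have been treated.
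\begin{enumerate}[{\rm (i)}]
\item \v{S}ver\'ak \cite{Sv} proved \eqref{eq-main} for $p=2$ on bounded sets whose complement has finitely many components.
\item Del Nin and Wu \cite{DW} proved it on bounded sets for $p>2$ when $|\partial\Om|=0$, or under a weaker technical condition. For $p\le 2$ they proved it when the complement is a finite disjoint union of closed sets, each connected or Ahlfors regular of dimension less than $2$. They also treat higher order spaces.
\end{enumerate}
To the best of our knowledge, these results leave the following problems open.

\smallskip
\noindent\textbf{Problem 1:} Does \eqref{eq-main} hold on every bounded open set? This is open even for $n=p=2$.

\noindent\textbf{Problem 2:} On a general open set, does every failure of \eqref{eq-main} come from the behaviour of the field at infinity?

\noindent\textbf{Problem 3:} Is the finite energy solution of \eqref{eq-Stokes} unique on every bounded open set?
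\smallskip

We answer all three in the affirmative. The first result settles Problem 1.

\begin{thm}\label{main1}
Let $n\ge2$ and $1<p<\infty$. If $\Om\subset\Rn$ is an open set of finite measure, then $V^p(\Om)=\widehat V^p(\Om)$.
\end{thm}

\begin{rem}
{\rm (a)} The set $\Om$ may be disconnected, its boundary may have positive measure, and neither a Hardy inequality nor a right inverse of the divergence is assumed.

{\rm (b)} A function in $W^{1,p}(\Rn)$ belongs to $W^{1,p}_0(\Om)$ exactly when it vanishes quasi-everywhere outside $\Om$; see \cite[Theorem 9.1.3]{AH}. Theorem \ref{main1} is therefore a spectral synthesis theorem, in the sense of \cite{HW}, for divergence-free fields.

{\rm (c)} The proof uses $p>1$ in an essential way. We make no claim about $p=1$ or about Sobolev spaces of higher order.
\end{rem}

For Problem 2 we have the following result.

\begin{thm}\label{main2}
Let $n\ge2$, $1<p<\infty$, and let $\Om\subset\Rn$ be any open set.
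\begin{enumerate}[{\rm (i)}]
\item A field $u\in W^{1,p}_0(\Om)$ belongs to $V^p(\Om)$ if and only if there are $u_k\in C_c^\infty(\Om;\Rn)$ with $u_k\to u$ in $W^{1,p}$ and $\|\dv u_k\|_{L^1}\to0$.
\item A field $u\in\widehat V^p(\Om)$ belongs to $V^p(\Om)$ whenever
\begin{equation}\label{eq-flux}
\liminf_{R\to\infty}\frac1R\int_{R<|x|<2R}|u|\,dx=0.
\end{equation}
\item If $p\le n/(n-1)$, then $V^p(\Om)=\widehat V^p(\Om)$. In particular, this holds for $p=2$ on every open subset of the plane.
\end{enumerate}
\end{thm}

\begin{rem}
The range in {\rm (iii)} is sharp, by Heywood's aperture domain $\Om=\{x_n\ne0\}\cup B(0,1)$. Let $\lambda=(1+x_n^2)^{1/2}$, and let $\psi$ be a test function on the unit ball of $\mathbb R^{n-1}$ with integral $1$. The field
\[
u(x',x_n)=\lambda^{1-n}\psi(x'/\lambda)\,(x_nx'/\lambda^2,\,1)
\]
belongs to $\widehat V^p(\Om)$ for $p>n/(n-1)$. Its flux through the aperture is $1$, whereas that flux vanishes on $V^p(\Om)$.
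\end{rem}

The answer to Problem 3 is a consequence of Theorem \ref{main1}.

\begin{thm}\label{main3}
Let $\Om\subset\Rn$ be an open set of finite measure and let $f\in W^{-1,2}(\Om)$. There is exactly one $u\in\widehat V^2(\Om)$ such that $-\Delta u+\nabla\pi=f$ in $\Om$ for some distribution $\pi$.
\end{thm}

One step of our proof parallels the method used by Bui and Duong \cite{BD} for Green operators on nonsmooth domains, which builds on \cite{Ca,SY}. A telescoping formula with compactly supported kernels is stopped according to the size of a maximal function. This produces atoms of the form $L^Mb$ with $b$ localized. Their cancellation comes from integration by parts and does not depend on the shape of the boundary. In a similar spirit, with the divergence in place of $L^M$, we split $\dv v$ into atoms $\dv(\chi_Qv)$. By duality, \eqref{eq-main} amounts to pairing $\dv v$ with a pressure $\pi$ which is only locally integrable in $\Om$. The atoms see only the oscillation of $\pi$, and this allows us to truncate $\pi$.

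Whitney cubes of $\Om$ cannot be used for the decomposition, because Hardy's inequality may fail. Our cubes meet the boundary, and so we need to bound the oscillation of $\pi$ across a thin part of the complement. This estimate, Theorem \ref{thm-osc}, is the main new ingredient. Several other ideas are borrowed: averaging over segments, as in \cite{Bo}; the selection of doubling balls, as in \cite{To}; covering an exceptional set by means of a dyadic potential, in the spirit of \cite{HW}; and the stopping time of Lerner's local oscillation formula \cite{Le}. We prove the versions that we need.

Section 2 contains the oscillation estimate. In Section 3 we construct the decomposition and prove the main results.

\medskip

\textbf{Notation.} All functions are real, and $q=p/(p-1)$. We write $A\lesssim B$ for $A\le CB$ and $A\sim B$ for a two-sided bound. The average of $f$ over $E$ is $\avg fE=\fint_Ef$, and $\mathcal M$ is the uncentred Hardy--Littlewood maximal operator over balls. The divergence of a matrix field is taken row by row, and $\Gamma$ is the radial fundamental solution of $\Delta$. Dyadic cubes are half open, $\mathcal D_j$ is the family of those with side $\ell(Q)=2^{-j}$, $x_Q$ is the centre of $Q$, and $\widehat Q$ is its parent. Concentric dilates are written $\lambda Q$ and $\lambda B$.

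\section{Oscillation of the pressure across thin sets}

In this section there is no domain and no velocity field. We fix
\[
s\in(n-2,n-1),\qquad \kappa=n-1-s\in(0,1).
\]
Implicit constants depend only on $n$ and $s$ unless otherwise stated.

\begin{thm}\label{thm-osc}
For every $\delta\in(0,1)$ there are $\varepsilon,C>0$, depending only on $n,s,\delta$, with the following property. Let $B$ be a ball of radius $\ell$, and let $G\in L^q(\Rn;\mathbb R^{n\times n})$ vanish outside $2B$. Suppose that a finite, possibly empty, family of balls $B(y_k,t_k)$ and numbers $h_k>0$ satisfy
\begin{equation}\label{eq-hyp}
\sum_kt_k^s\le\varepsilon\ell^s,\qquad
\frac1t\int_{B(y_k,t)}|G|\le\Big(\frac t{t_k}\Big)^sh_k\quad\text{for all }t\ge t_k.
\end{equation}
Let $\pi:2B\to\mathbb R$ be measurable. Assume that $\pi$ is locally integrable and satisfies $\nabla\pi=\dv G$ in the open set $O=2B\setminus\bigcup_k\overline B(y_k,t_k)$. Then there is $\gamma\in\mathbb R$ such that
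\[
\Big|\Big\{x\in B:|\pi(x)-\gamma|>C\Big(\ell^{-n}\|G\|_{L^1}+\ell^{1-n}\sum_kh_k\Big)\Big\}\Big|\le\delta|B|.
\]
\end{thm}

The theorem is proved at the end of the section. We remove the balls from the smallest to the largest by successive averaging. The number of steps is unbounded, so no step may multiply the accumulated error by a constant larger than $1$. By scaling we assume throughout that $B=B(0,1)$, and we put $h=\sum_kh_k$.

\subsection{Some covering and averaging estimates}

We first replace the given balls by balls with a doubling property.

\begin{lem}\label{lem-cover}
Assume \eqref{eq-hyp}. There are finitely many points $x_i$ and numbers $r_i,m_i>0$ such that:
\begin{enumerate}[{\rm (i)}]
\item $\bigcup_k\overline B(y_k,t_k)\subset\bigcup_i\overline B(x_i,3r_i)$;
\item $\sum_ir_i^s\le2\varepsilon$ and $\sum_im_i\le2h$;
\item for all $i$ and $t\ge r_i$,
\[
\sum_{i':\,|x_{i'}-x_i|\le t}m_{i'}\le\Big(\frac{2t}{r_i}\Big)^sm_i,\qquad
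\frac1t\int_{B(x_i,t)}|G|\le\Big(\frac t{r_i}\Big)^sm_i;
\]
\item for all $x\in\Rn$ and $t>0$, the sum of $(r_i/t)^s$ over the indices with $|x-x_i|\le t$ and $r_i\le t$ is at most $4^s$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that the family is not empty. Put $\lambda=h/\varepsilon$ and let $\mu$ be the sum of the point masses $h_k+\lambda t_k^s$ placed at $y_k$. Then $\mu(\Rn)\le2h$. For each $k$, choose $t_k'\ge t_k$ which maximizes $t^{-s}\mu(\overline B(y_k,t))$ on $[t_k,\infty)$. Then
\begin{equation}\label{eq-mass}
\mu(\overline B(y_k,t_k'))\ge(t_k'/t_k)^sh_k+\lambda (t_k')^s.
\end{equation}
By Vitali's lemma, we can select disjoint balls $\overline B(x_i,r_i)$ among the $\overline B(y_k,t_k')$ whose triples cover all of them. Set $m_i=\mu(\overline B(x_i,r_i))$.

Property (i) is clear. Property (ii) and the second inequality in (iii) follow from \eqref{eq-mass} and \eqref{eq-hyp}. If $t\ge r_i$ and $|x_{i'}-x_i|\le t$, then $r_{i'}\le t$ by disjointness. Hence the first sum in (iii) is at most $\mu(\overline B(x_i,2t))$, and the bound follows from the choice of $r_i$.

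For (iv), let $S$ be the sum of $m_i$ over the indices in question. For each of them, (iii) gives $S\le(4t/r_i)^sm_i$. Thus $(r_i/t)^s\le4^sm_i/S$, and we sum over $i$.
\end{proof}

Fix a radial function $\rho\in C_c^\infty(B(0,1))$ with $\rho\ge0$ and $\int\rho=1$, and write $\rho_L=L^{-n}\rho(\cdot/L)$. Put
\[
\alpha=\frac{\kappa}{2(n-1)},\qquad\beta=\frac{\alpha\kappa}{2(n-1)}.
\]
Let $A\ge1$ and $L>0$, and let $I$ be a set of indices from Lemma \ref{lem-cover} such that $r_i\le L/A$ for $i\in I$. We define
\begin{equation}\label{eq-radii}
\begin{gathered}
\varrho_i=r_i(L/r_i)^\beta,\qquad \varrho_i'=r_i(L/r_i)^\alpha,\\
E=\bigcup_{i\in I}B(x_i,\varrho_i),\qquad E'=\bigcup_{i\in I}B(x_i,\varrho_i'),\qquad w=\one_{\Rn\setminus E'}.
\end{gathered}
\end{equation}
Note that $r_i\le\varrho_i\le\varrho_i'\le L$. For $z\in\Rn$ let $I(z)=\{i\in I:|x_i-z|<2L\}$. Only these indices contribute to $E'\cap\overline B(z,L)$.

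The important feature of the next lemma is the coefficient $1$ in front of $\rho_L*\nu$.

\begin{lem}\label{lem-average}
There is $A_0=A_0(n,s)$ such that the following holds for $A\ge A_0$. We have $\rho_L*w\ge1/2$ everywhere. Let $f$ be $C^1$ in a neighbourhood of $\overline B(z,L)\setminus E$, and let $\nu\ge0$ satisfy $|\nabla f|\le\nu$ on $B(z,L)\setminus E$ and
\begin{equation}\label{eq-growth}
\int_{B(z,L)\cap B(x_i,t)}\nu\le\Big(\frac t{r_i}\Big)^sN_i\qquad\text{for }i\in I(z),\ t\ge\varrho_i.
\end{equation}
Then the function $\bar f=\dfrac{\rho_L*(wf)}{\rho_L*w}$ satisfies
\[
|\nabla\bar f(z)|\le\rho_L*\nu(z)+CA^{-\kappa/2}L^{-n}\sum_{i\in I(z)}N_i,
\]
where $C=C(n,s)$.
\end{lem}

\begin{proof}
By scaling we take $L=1$; of Lemma \ref{lem-cover} we use only (iv), which is scale invariant. Write $D=B(z,1)$. All sums are over $I(z)$. We may replace $\nu$ by $|\nabla f|\one_{D\setminus E}$. We have
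\begin{equation}\label{eq-small}
(\varrho_i')^{n-1}=r_i^{s+\kappa/2}\le A^{-\kappa/2}r_i^s,\qquad\sum_ir_i^s\lesssim1.
\end{equation}
Hence $1-\rho*w(z)\lesssim\sum_i(\varrho_i')^{n-1}\lesssim A^{-\kappa/2}$, which is at most $1/2$ for large $A$.

We use the normalized measure on the unit sphere. The set of directions $\theta$ for which the line $x+\mathbb R\theta$ meets a ball $B(y,\varrho)$ has measure at most
\begin{equation}\label{eq-directions}
C\Big(\frac{\varrho}{\varrho+|x-y|}\Big)^{n-1}.
\end{equation}

\textbf{Step 1.} We show that
\begin{equation}\label{eq-pointwise}
|f(x)-\bar f(z)|\lesssim J(x):=\int_D\frac{\nu(y)}{|x-y|^{n-1}}\,dy\qquad\text{for }x\in D\setminus E'.
\end{equation}
For such $x$, the number $t=|x-x_i|$ satisfies $r_i^{1-\alpha}\le t\le3$. Therefore
\[
\Big(\frac{\varrho_i}t\Big)^{n-1}
=\Big(\frac{r_i}t\Big)^{s}\Big(\frac{r_i}t\Big)^{\kappa}r_i^{-\beta(n-1)}
\le\Big(\frac{r_i}t\Big)^sr_i^{\alpha\kappa/2}
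\le\Big(\frac{r_i}t\Big)^s\Big(\frac tA\Big)^{\alpha\kappa/4}.
\]
We group the indices by the dyadic size of $t$ and apply Lemma \ref{lem-cover}(iv). This gives $\sum_i(\varrho_i/|x-x_i|)^{n-1}\lesssim A^{-\alpha\kappa/4}$. By \eqref{eq-directions}, for large $A$ the set
\[
S_x=\{y\in D:[x,y]\cap E=\emptyset\}
\]
has measure at least $\frac34|D|$. If $x,x'\in D\setminus E'$, then $|S_x\cap S_{x'}|\ge\frac12|D|$. For $y$ in this intersection,
\[
|f(x)-f(x')|\le\int_{[x,y]}\nu+\int_{[x',y]}\nu.
\]
Averaging in $y$ and using polar coordinates, we obtain $|f(x)-f(x')|\lesssim J(x)+J(x')$. We now average in $x'$ against $\rho(z-x')w(x')$. Since $\int_DJ\lesssim\int_D\nu\lesssim J(x)$, this proves \eqref{eq-pointwise}.

\textbf{Step 2.} Let $\tilde f=w\,(f-\bar f(z))\one_D$. The quotient rule gives
\begin{equation}\label{eq-quotient}
\nabla\bar f(z)=\frac{(\nabla\rho*\tilde f)(z)}{(\rho*w)(z)}.
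\end{equation}
Let $T_\theta$ be the union of the lines parallel to $\theta$ which meet one of the balls $B(x_i,\varrho_i')$, $i\in I(z)$. On every other line parallel to $\theta$ we may integrate by parts. Thus
\[
|(\partial_\theta\rho*\tilde f)(z)|\le\int_{D\setminus E}\rho(z-x)|\theta\cdot\nabla f(x)|\,dx+C\int_{D\cap T_\theta}|\tilde f|.
\]
For a unit vector $e$ and any $\xi\in\Rn$,
\[
e\cdot\xi=n\int(e\cdot\theta)(\theta\cdot\xi)\,d\theta,\qquad
n\int|e\cdot\theta|\,|\theta\cdot\xi|\,d\theta\le|\xi|,
\]
where the inequality follows from Cauchy--Schwarz. Combining these facts with \eqref{eq-directions} and \eqref{eq-pointwise}, we get
\begin{equation}\label{eq-lines}
|(\nabla\rho*\tilde f)(z)|\le\rho*\nu(z)+C\sum_i(\varrho_i')^{n-1}\int_D\frac{J(x)\,dx}{(\varrho_i'+|x-x_i|)^{n-1}}.
\end{equation}

Fix $b$ with $n-1<b<s+1$. Since $\varrho_i'+|x-x_i|\le4$ on $D$, we may replace the exponent $n-1$ in the denominator by $b$, at the cost of a constant. Since $1<b<n$,
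\[
\int_{\Rn}|x-y|^{1-n}(\varrho_i'+|x-x_i|)^{-b}\,dx\lesssim(\varrho_i'+|y-x_i|)^{1-b}.
\]
So the integral in \eqref{eq-lines} is bounded by a constant times
\[
\int_D\nu(y)(\varrho_i'+|y-x_i|)^{1-b}\,dy\lesssim r_i^{-s}N_i.
\]
Here we summed \eqref{eq-growth} over dyadic annuli, using $s+1-b>0$. By \eqref{eq-small}, the last term of \eqref{eq-lines} is at most $CA^{-\kappa/2}\sum_iN_i$. Finally, by \eqref{eq-growth} with $t=3$,
\[
\Big(\frac1{\rho*w(z)}-1\Big)\rho*\nu(z)\lesssim\sum_i(\varrho_i')^{n-1}\int_D\nu\lesssim A^{-\kappa/2}\sum_iN_i.
\]
The lemma now follows from \eqref{eq-quotient}.
\end{proof}

\subsection{Proof of the oscillation estimate}

\begin{proof}[Proof of Theorem \ref{thm-osc}]
We use constants $A,\Lambda,K$, depending only on $n$ and $s$, which are chosen in this order. We require
\[
A\ge A_0,\qquad A^\beta\ge6,\qquad\Lambda^\beta\ge4A.
\]
Take $x_i,r_i,m_i$ from Lemma \ref{lem-cover}, and for $j\ge1$ put
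\[
L_j=\Lambda^{-j},\qquad I_j=\{i:L_{j+1}/A<r_i\le L_j/A\}.
\]
If $\varepsilon$ is small, every index belongs to some $I_j$. Choose $j_*\ge2$ such that $I_j=\emptyset$ for $j\ge j_*$. Let $\varrho_i$, $E_j$, $w_j$ and $I_j(z)$ be the objects defined in and after \eqref{eq-radii} for $L=L_j$ and $I=I_j$. For $i\in I_j$ we have $\varrho_i\ge6r_i$ and $\varrho_i>L_{j+1}\Lambda^\beta/A\ge4L_{j+1}$. Hence
\begin{equation}\label{eq-room}
3r_i+2L_{j+1}<\varrho_i\le L_j.
\end{equation}

\textbf{Step 1: the averaged pressures.} For $1\le j\le j_*$ let
\[
O_j=B(0,2-2L_j)\setminus\bigcup_{i\in I_1\cup\dots\cup I_{j-1}}\overline B(x_i,3r_i+2L_j).
\]
If $z\in O_{j_*}$, then $\overline B(z,L_{j_*})\subset O$. If $j<j_*$ and $z\in O_j$, then \eqref{eq-room} gives
\begin{equation}\label{eq-nested}
\overline B(z,L_j)\setminus E_j\subset O_{j+1}.
\end{equation}
We may therefore define smooth functions $\pi_j$ on $O_j$, and functions $G_j,\nu_j$ on $\Rn$, by downward induction. We start with
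\[
\pi_{j_*}=\rho_{L_{j_*}}*\pi,\qquad G_{j_*}=\rho_{L_{j_*}}*G,\qquad\nu_{j_*}=0,
\]
and for $j<j_*$ we set
\begin{gather*}
\pi_j=\frac{\rho_{L_j}*(w_j\pi_{j+1})}{\rho_{L_j}*w_j},\qquad G_j=\rho_{L_j}*G_{j+1},\\
\nu_j=\rho_{L_j}*\nu_{j+1}+K\sum_{i\in I_j}m_i\frac{\one_{B(x_i,2L_j)}}{|B(x_i,2L_j)|}.
\end{gather*}
By induction, $\nu_j$ is a sum over $i\in I_j\cup I_{j+1}\cup\cdots$ of nonnegative functions with integral $Km_i$ which vanish outside $B(x_i,2L_j)$. In particular $\|\nu_j\|_{L^1}\le2Kh$.

\textbf{Step 2: the error bound.} We claim that, for suitable $A$ and $K$,
\begin{equation}\label{eq-induction}
|\nabla\pi_j-\dv G_j|\le\nu_j\qquad\text{in }O_j.
\end{equation}
This is clear for $j=j_*$. Assume it for $j+1$, and let $z\in O_j$. If $I_j(z)=\emptyset$, then $\pi_j=\rho_{L_j}*\pi_{j+1}$ near $z$, and \eqref{eq-induction} at $z$ follows by convolution.

Suppose now that $I_j(z)\ne\emptyset$, and let $i\in I_j(z)$. For $t\ge\varrho_i$ we have $t+2L_{j+1}\le2t$. The description of $\nu_{j+1}$ and Lemma \ref{lem-cover}(iii) give
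\[
\int_{B(x_i,t)}\nu_{j+1}\le K(4t/r_i)^sm_i.
\]
The function $G_{j+1}$ is the convolution of $G$ with $\rho_{L_{j+1}}$ and a probability measure, and the total kernel is supported in $B(0,L_j)$. Since $L_j<A\Lambda r_i$, Lemma \ref{lem-cover}(iii) also gives
\begin{equation}\label{eq-Gpart}
\int_{B(z,L_j)}|\dv G_{j+1}|\le\frac C{L_{j+1}}\int_{B(x_i,4L_j)}|G|\le C_*m_i,
\qquad C_*=C\Lambda(A\Lambda)^s.
\end{equation}
By \eqref{eq-nested}, we can apply Lemma \ref{lem-average} with
\[
f=\pi_{j+1},\qquad\nu=\nu_{j+1}+|\dv G_{j+1}|,\qquad N_i=(4^sK+C_*)m_i.
\]
Moreover, \eqref{eq-Gpart} yields
\[
|\dv G_j(z)|\le\rho_{L_j}*|\dv G_{j+1}|(z)\lesssim C_*L_j^{-n}m_i.
\]
Altogether,
\[
|\nabla\pi_j(z)-\dv G_j(z)|\le\rho_{L_j}*\nu_{j+1}(z)+C_0\big(A^{-\kappa/2}K+C_*\big)\sum_{i\in I_j(z)}\frac{m_i}{|B(x_i,2L_j)|},
\]
with $C_0=C_0(n,s)$. We fix $A$ so that also $C_0A^{-\kappa/2}\le1/2$, then fix $\Lambda$, and take $K=2C_0C_*$. The right-hand side is then at most $\nu_j(z)$, which proves \eqref{eq-induction}.

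\textbf{Step 3: comparison of $\pi$ and $\pi_1$.} Let $Z=\bigcup_j\bigcup_{i\in I_j}\overline B(x_i,2L_j)$. Then
\[
|Z|\lesssim\sum_ir_i^n\le\sum_ir_i^s\le2\varepsilon,
\]
and we fix $\varepsilon$ so that $|Z|\le\delta|B|/2$. By \eqref{eq-room}, each $x\in B\setminus Z$ lies in every $O_j$ and has $I_j(x)=\emptyset$ for every $j$.

Let $P=\Gamma*\dv\dv G$. The map $G\mapsto P$ is a combination of second order Riesz transforms, so it is of weak type $(1,1)$; see \cite[Chapter II]{St}. Define $P_j$ from $P$ by the convolutions which define $G_j$ from $G$. Put $f_j=\pi_j-P_j$ and $e_j=\nabla\pi_j-\dv G_j$. Then $\Delta f_j=\dv e_j$ in $O_j$. Also $\pi-P$ is harmonic in $O$, so that $f_{j_*}=\pi-P$ a.e.\ in $O_{j_*}$.

Since $\rho$ is radial, $\Gamma_L=\Gamma-\rho_L*\Gamma$ is supported in $\overline B(0,L)$. Moreover $f-\rho_L*f=\Gamma_L*\Delta f$ for smooth $f$, and $\|\nabla \Gamma_L\|_{L^1}=CL$. For $x\in B\setminus Z$ we have $f_j(x)=\rho_{L_j}*f_{j+1}(x)$, and so \eqref{eq-induction} gives
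\[
|f_{j+1}(x)-f_j(x)|=|\Gamma_{L_j}*\dv e_{j+1}(x)|\le|\nabla \Gamma_{L_j}|*\nu_{j+1}(x).
\]
Summing in $j$, we obtain
\begin{equation}\label{eq-L1}
\int_{B\setminus Z}|\pi-P-\pi_1+P_1|\lesssim\sum_jL_j\|\nu_{j+1}\|_{L^1}\lesssim h.
\end{equation}

Finally, $B\subset O_1$, and $L_1$ depends only on $n$ and $s$. Since $\nabla^2\Gamma*\rho_{L_1}$ is bounded, $|P_1|\lesssim\|G\|_{L^1}$. On $B$ we also have
\[
|\nabla\pi_1|\le|\dv G_1|+\nu_1\lesssim\|G\|_{L^1}+h.
\]
Take $\gamma=\pi_1(0)$. The theorem follows from these bounds, Chebyshev's inequality applied to \eqref{eq-L1}, and the weak type estimate for $P$.
\end{proof}

\section{Truncation of the pressure and density of solenoidal fields}

Let $\Om\subset\Rn$ be open and let $F=\Rn\setminus\Om$. Write $T_Nt=\max(-N,\min(t,N))$. The main results are derived from the following proposition.

\begin{prop}\label{prop-trunc}
Let $u_0=0$, and let $u_k\in C_c^\infty(\Om;\Rn)$ satisfy $\sum_{k\ge1}\|u_k-u_{k-1}\|_{W^{1,p}}<\infty$. Let $\pi\in L^q_{\rm loc}(\Om)$ satisfy
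\[
\nabla\pi=G^0+\dv G^1\quad\text{in }\Om,\qquad G^0\in L^q(\Rn;\Rn),\quad G^1\in L^q(\Rn;\mathbb R^{n\times n}).
\]
Then
\[
\lim_{N\to\infty}\ \sup_k\Big|\int_\Om(\pi-T_N\pi)\dv u_k\,dx\Big|=0.
\]
\end{prop}

We keep these data until the end of Subsection 3.2, and we put $\pi=0$ on $F$. Implicit constants now depend only on $n$ and $p$.

\subsection{Oscillation estimates on good cubes}

Fix $p_0$ with $\max(1,p-1)<p_0<p$. Choose the exponent $s$ of Section 2 so that
\begin{equation}\label{eq-kappa}
0<\kappa=n-1-s<\min\{1,(p_0-1)/2\}.
\end{equation}
Define
\[
U_k=\sum_{i=1}^k|u_i-u_{i-1}|,\qquad U=\lim_{k\to\infty}U_k,
\]
and
\[
g=U+\sum_{k\ge1}|\nabla(u_k-u_{k-1})|+\big(|G^1|+\mathcal MG^0\big)^{q-1}\in L^p(\Rn).
\]
Each $U_k$ is Lipschitz and vanishes on $F$. We have $|u_k|\le U$, and each of $|\nabla u_k|$, $|\nabla U_k|$, $|\nabla U|$ is at most $g$. We may assume $g\not\equiv0$. For a dyadic cube $Q$, set
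\[
H=(\mathcal Mg^{p_0})^{1/p_0},\qquad
H_Q=\sup_{B\supset Q}\Big(\fint_Bg^{p_0}\Big)^{1/p_0},\qquad d_Q=\ell(Q)H_Q,
\]
where the supremum is over balls. Then $H\in L^p(\Rn)$, $g\le H$ a.e., and
\[
0<H_{\widehat Q}\le H_Q\le H(x)\qquad\text{for }x\in Q.
\]

We record three standard facts. First, if $Q\subset\lambda Q'$ and $Q'\subset\lambda Q$, then enlarging balls and applying Poincar\'e's inequality gives
\begin{equation}\label{eq-neigh}
H_Q\sim H_{Q'},\qquad|\avg fQ-\avg f{Q'}|\lesssim d_Q\quad\text{for }f=U\text{ or }U_k,
\end{equation}
with constants depending also on $\lambda$. Second, the pointwise form of Poincar\'e's inequality gives
\begin{equation}\label{eq-Upoint}
|U(x)-\avg UQ|+d_Q\lesssim\ell(Q)H(x)\qquad\text{for a.e. }x\in5Q.
\end{equation}
Third, $H^{p_0}\le\mathcal M(g^{p_0}\one_{3Q})+CH_Q^{p_0}$ on $Q$. By the weak type $(1,1)$ of $\mathcal M$, the set $\{x\in Q:H(x)\ge\lambda H_Q\}$ has measure at most $C\lambda^{-p_0}|Q|$. Since $p_0>1$, it follows that
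\begin{equation}\label{eq-A1}
\int_{\{x\in Q:\,H\ge\lambda H_Q\}}H\lesssim\lambda^{1-p_0}H_Q|Q|\quad(\lambda\ge1),
\qquad\int_{3Q}H\lesssim H_Q|Q|.
\end{equation}

\begin{defn}
A dyadic cube $Q$ is \emph{good} if $\ell(Q)\le1$ and $\avg UQ>Md_Q$. Otherwise it is \emph{bad}.
\end{defn}

Here $M=M(n,p)$ is a large constant, which is fixed in the next proof. We take it so large that $|\avg UR-\avg U{\widehat R}|\le\frac14Md_{\widehat R}$ for every dyadic cube $R$. Put $\delta_0=2^{-n-3}$.

\begin{lem}\label{lem-good}
For every good cube $Q$ there are numbers $\gamma_Q\in\mathbb R$ and $\omega'(Q)\ge0$ such that
\begin{equation}\label{eq-osc}
|\{x\in3Q:|\pi(x)-\gamma_Q|>\omega(Q)\}|\le\delta_0|Q|,\qquad
\omega(Q):=C\big(H_Q^{p-1}+\omega'(Q)\big),
\end{equation}
and
\begin{equation}\label{eq-sum}
\sum_{Q\ {\rm good}}\omega'(Q)H_Q|Q|\lesssim\|H\|_{L^p}^p.
\end{equation}
\end{lem}

\begin{proof}
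Let $Q$ be good. Write $\ell=\ell(Q)$ and $B=B(x_Q,2\sqrt n\,\ell)\supset3Q$. Let $\mathcal N(Q)$ consist of the dyadic cubes of side $\ell$ which meet $\overline{2B}$. There are boundedly many of them, and \eqref{eq-neigh} applies to each.

\textbf{Step 1: a family of covers of $F\cap\overline{2B}$.} Let $Q'\in\mathcal N(Q)$. Call a dyadic cube $R\subsetneq Q'$ a \emph{peak} if
\begin{equation}\label{eq-peak}
\ell(R)^{1/2}H_R\ge\ell(R')^{1/2}H_{R'}\qquad\text{for all dyadic }R'\text{ with }R\subset R'\subset Q'.
\end{equation}
For a dyadic cube $R\subset Q'$, put
\[
\Sigma(R)=\sum_{R\subset R'\subset Q'}d_{R'},\qquad
\Sigma^*(R)=\sum_{\substack{R\subset R'\subsetneq Q'\\ R'\text{ a peak}}}d_{R'}.
\]
Given a dyadic cube $R'\subset Q'$, let $R''$ be the smallest cube containing it which is a peak or equals $Q'$. Then $d_{R'}\le(\ell(R')/\ell(R''))^{1/2}d_{R''}$. Summing a geometric series gives
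\begin{equation}\label{eq-Sigma}
\Sigma(R)\le4\big(d_{Q'}+\Sigma^*(R)\big).
\end{equation}

Let $x\in F\cap Q'$. Since $U_k$ is continuous and $U_k(x)=0$, telescoping \eqref{eq-neigh} gives $\avg{U_k}{Q'}\lesssim\sup_{R\ni x}\Sigma(R)$. We let $k\to\infty$ and use \eqref{eq-neigh} and \eqref{eq-Sigma} to get
\[
\avg UQ\lesssim d_Q+\sup_{R\ni x}\Sigma^*(R).
\]
Put $\tau_0=c\avg UQ$, where $c=c(n,p)$ is small. As $Q$ is good, for large $M$ we obtain $\sup_{R\ni x}\Sigma^*(R)>\tau_0$. Consequently, for each $0<\tau<\tau_0$, the family
\[
\mathcal C_\tau=\{R:R\text{ is a peak in some }Q'\in\mathcal N(Q),\ \Sigma^*(\widehat R)\le\tau<\Sigma^*(R)\}
\]
covers $F\cap\overline{2B}$.

Let $\mathcal R(Q)=\bigcup_{0<\tau<\tau_0}\mathcal C_\tau$. For $R\in\mathcal R(Q)$, we use $d_R\lesssim d_{\widehat R}$ and \eqref{eq-Sigma} to find
\[
\Sigma(R)\lesssim\Sigma(\widehat R)\lesssim d_Q+\tau_0\le(M^{-1}+c)\avg UQ.
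\]
Also $|\avg UR-\avg UQ|\lesssim d_Q+\Sigma(R)$. We now fix $c$ so small that, for all large $M$,
\begin{equation}\label{eq-level}
\Sigma(R)\le\avg UQ,\qquad\tfrac12\avg UQ\le\avg UR\le\tfrac32\avg UQ\qquad(R\in\mathcal R(Q)).
\end{equation}

\textbf{Step 2: the choice of one cover.} A peak $R$ belongs to $\mathcal C_\tau$ for a set of $\tau$ of measure at most $d_R$. A peak of side $2^{-k}\ell$ in $Q'$ satisfies $H_R\ge2^{k/2}H_{Q'}$. By \eqref{eq-A1}, the sum of $H_R|R|$ over such peaks is at most $C2^{-k(p_0-1)/2}H_Q|Q|$. Since $d_R\ell(R)^s=\ell(R)^{-\kappa}H_R|R|$, condition \eqref{eq-kappa} gives
\[
\frac1{\tau_0}\int_0^{\tau_0}\sum_{R\in\mathcal C_\tau}\ell(R)^s\,d\tau
\lesssim\frac{d_Q\ell^s}{\tau_0}\sum_{k\ge1}2^{k\kappa-k(p_0-1)/2}\lesssim\frac{\ell^s}M.
\]
Define
\[
\omega'(Q)=\frac{\ell^{1-n}}{\avg UQ}\sum_{R\in\mathcal R(Q)}H_R^p|R|.
\]
This number is finite by \eqref{eq-jumps} below, and
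\[
\frac1{\tau_0}\int_0^{\tau_0}\sum_{R\in\mathcal C_\tau}H_R^{p-1}\ell(R)^{n-1}\,d\tau\lesssim\ell^{n-1}\omega'(Q).
\]
Choose $\tau$ for which both sums are at most three times their averages. By compactness, finitely many of the balls $B(x_R,t_R)$, with $R\in\mathcal C_\tau$ and $t_R=\sqrt n\,\ell(R)$, cover $F\cap\overline{2B}$.

\textbf{Step 3: proof of \eqref{eq-osc}.} Let
\[
G=\big(G^1+\nabla\Gamma*(G^0\one_{2B})\big)\one_{2B},
\]
where the gradient is taken componentwise. Then $\nabla\pi=\dv G$ in $2B\cap\Om$. Since $\ell\le1$, we have $|G|\lesssim|G^1|+\mathcal MG^0\le g^{p-1}$. As $p_0>p-1$, H\"older's inequality gives $\|G\|_{L^1}\lesssim\ell^nH_Q^{p-1}$.

Let $R\in\mathcal C_\tau$ and $t_R\le t\le\sqrt n\,\ell$. Let $R'$ be a dyadic cube with $R\subset R'\subset Q'$ and $\ell(R')\sim t$. By \eqref{eq-peak} and the inequality $\kappa<(p-1)/2$,
\[
\frac1t\int_{B(x_R,t)}|G|\lesssim t^{n-1}H_{R'}^{p-1}
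\lesssim t^{n-1}\Big(\frac{t_R}t\Big)^{(p-1)/2}H_R^{p-1}
\lesssim\Big(\frac t{t_R}\Big)^sH_R^{p-1}\ell(R)^{n-1}.
\]
For $t>\sqrt n\,\ell$ the left side is at most $C\ell^{n-1}H_{Q'}^{p-1}$, so the same bound holds. Thus the second condition in \eqref{eq-hyp} holds with $h_R=CH_R^{p-1}\ell(R)^{n-1}$.

Let $\delta=\delta_0|Q|/|B|$, which depends only on $n$. We fix $M$ so large that the first condition in \eqref{eq-hyp} holds with the corresponding $\varepsilon$. Theorem \ref{thm-osc} now gives \eqref{eq-osc}.

\textbf{Step 4: proof of \eqref{eq-sum}.} Every peak belongs to the family $\mathcal J$ of dyadic cubes with $H_R\ge\sqrt2H_{\widehat R}$. The numbers $H_R$ increase geometrically along the cubes of $\mathcal J$ which contain a given point. Hence
\begin{equation}\label{eq-jumps}
\sum_{R\in\mathcal J}H_R^p|R|\lesssim\|H\|_{L^p}^p.
\end{equation}
The left side of \eqref{eq-sum} equals
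\[
\sum_{R\in\mathcal J}H_R^p|R|\sum_{Q:\,R\in\mathcal R(Q)}\frac{d_Q}{\avg UQ}.
\]
Fix $R$ for which the inner sum is not empty, and let $Q_0$ be a largest cube in that sum. Each $Q$ in the sum determines an ancestor $Q'\in\mathcal N(Q)$ of $R$ with $d_Q\sim d_{Q'}$, and each ancestor arises boundedly many times. So $\sum_Qd_Q\lesssim\Sigma(R)$, where $\Sigma$ is formed with respect to $Q_0$. By \eqref{eq-level}, $\Sigma(R)\le\avg U{Q_0}$, and all the numbers $\avg UQ$ are comparable to $\avg UR$. The inner sum is therefore bounded, and \eqref{eq-sum} follows from \eqref{eq-jumps}.
\end{proof}

The terms $H_Q^{p-1}$ in \eqref{eq-osc} cannot be summed over all scales. A stopping time reduces them to a sparse family.

\begin{lem}\label{lem-majorant}
There is a function $W\ge0$ with $\int_{\Rn}HW\lesssim\|H\|_{L^p}^p$ such that the following holds for a.e.\ $x$. If $Q$ is good, $x\in2Q$, and every dyadic cube $R\ni x$ with $\ell(R)\le\ell(Q)$ is good, then
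\[
|\pi(x)-\gamma_Q|\lesssim W(x).
\]
\end{lem}

\begin{proof}
Call a good cube a \emph{root} if its parent is bad. The \emph{tree} of a root $Q_0$ consists of the dyadic cubes $R\subset Q_0$ such that every dyadic cube between $R$ and $Q_0$, inclusive, is good. Each good cube belongs to exactly one tree. For a tree $\mathcal T$ let
\[
H_{\mathcal T}(x)=\sup\{H_R:x\in R\in\mathcal T\},
\]
with value $0$ if there is no such cube. If $R$ is bad and $\widehat R$ is good, then
\[
M\ell(R)H_R\ge\avg UR\ge\tfrac34Md_{\widehat R}=\tfrac32M\ell(R)H_{\widehat R}.
\]
Thus $H_{\mathcal T}(x)$ grows by a factor of at least $3/2$ from one tree to the next along the cubes containing $x$. Therefore
\begin{equation}\label{eq-trees}
\sum_{\mathcal T}H_{\mathcal T}^p\lesssim H^p.
\end{equation}

For a good cube $S$ let $E_S=\{x\in S:|\pi(x)-\gamma_S|>\omega(S)\}$. In each tree $\mathcal T$ we define stopping cubes, beginning with the root. The successors of a stopping cube $S$ are the maximal cubes $R\in\mathcal T$ such that $R\subset S$ and $|R\cap E_S|>2\delta_0|R|$. By \eqref{eq-osc}, their total measure is at most $|S|/2$. Within one tree, the parts of the stopping cubes not covered by their successors are disjoint. If $\mathcal S$ denotes the family of stopping cubes of all trees, then \eqref{eq-trees} gives
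\[
\sum_{S\in\mathcal S}H_S^p|S|\le2\sum_{\mathcal T}\int H_{\mathcal T}^p\lesssim\|H\|_{L^p}^p.
\]
Set
\[
W=H^{p-1}+\sum_{S\in\mathcal S}H_S^{p-1}\one_S+\sum_{Q\ {\rm good}}\omega'(Q)\one_{3Q}.
\]
The bound for $\int HW$ follows from \eqref{eq-A1} and \eqref{eq-sum}.

Let $S$ be a stopping cube of $\mathcal T$. Suppose that $R\in\mathcal T$, $R\subset S$, and $R$ is not strictly contained in a successor of $S$. Then $|R\cap E_S|\le2^{n+1}\delta_0|R|=|R|/4$. So $R$ contains a point outside $E_S\cup E_R$, and
\begin{equation}\label{eq-chain}
|\gamma_R-\gamma_S|\le\omega(R)+\omega(S).
\end{equation}

Now let $x$ and $Q$ be as in the statement, and let $R\ni x$ be the dyadic cube of side $\ell(Q)$. Then $R\subset3Q$, and \eqref{eq-osc} for these two cubes gives $|\gamma_Q-\gamma_R|\le\omega(Q)+\omega(R)$. All smaller dyadic cubes containing $x$ belong to the tree of $R$. Outside a null set, $x$ lies in only finitely many stopping cubes $S_0\supset\dots\supset S_k$ of this tree, and $x\notin E_{S_k}$ by the Lebesgue differentiation theorem. Apply \eqref{eq-chain} to consecutive cubes $S_i$, and to $R$ and the smallest $S_i$ containing it. This yields
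\[
|\pi(x)-\gamma_Q|\lesssim\omega(Q)+\omega(R)+\sum_{i=0}^k\omega(S_i)\lesssim W(x).\qedhere
\]
\end{proof}

\subsection{An atomic decomposition of the divergence}

The next lemma provides atoms which live where Lemma \ref{lem-majorant} applies. Their majorants do not depend on $k$.

\begin{lem}\label{lem-atoms}
There are functions $b_Q\ge0$, indexed by the good cubes, such that:
\begin{enumerate}[{\rm (i)}]
\item $\sum_Qb_Q\lesssim H$ a.e.;
\item if $b_Q(x)\ne0$, then $x\in2Q$ and every dyadic cube $R\ni x$ with $\ell(R)\le\ell(Q)$ is good;
\item for each $k$ we have $\dv u_k=\sum_Qa_{Q,k}$ a.e., where $a_{Q,k}$ vanishes outside the support of $u_k$, $|a_{Q,k}|\le b_Q$ a.e., and $\int a_{Q,k}=0$.
\end{enumerate}
\end{lem}

\begin{proof}
For $j\ge0$ let $Y_j$ be the union of the cubes $5Q$ over the bad $Q\in\mathcal D_j$. Choose a smooth function $\eta_j:\Rn\to[0,1]$, supported in $Y_j$, such that $\eta_j=1$ on $3Q$ for each bad $Q\in\mathcal D_j$ and $|\nabla\eta_j|\lesssim2^j$. Put $\eta_{-1}=1$ and $Y_{-1}=\Rn$. Choose also a smooth nonnegative partition of unity $\{\varphi_Q\}_{Q\in\mathcal D_j}$, with $\varphi_Q$ supported in $2Q$ and $|\nabla\varphi_Q|\lesssim2^j$.

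For a.e.\ $x\in Y_j$ we have $2^jU(x)\lesssim H(x)$. For $j\ge0$ this follows from \eqref{eq-Upoint} and the definition of a bad cube, and for $j=-1$ from $U\le g$. Summing a geometric series, we get
\begin{equation}\label{eq-Hardy}
U\sum_{j\ge-1}2^j\one_{Y_j}\lesssim H\qquad\text{a.e.}
\end{equation}
In particular, almost every point of $X=\{U>0\}$ lies in only finitely many $Y_j$. At such points we define
\[
\chi_Q=\varphi_Q\,\eta_{j-1}\prod_{i\ge j}(1-\eta_i)\qquad(Q\in\mathcal D_j,\ j\ge0),
\]
and we define $\nabla\chi_Q$ by the product rule. Both are finite expressions. Elsewhere we set both equal to zero. Since
\[
\eta_{j-1}\prod_{i\ge j}(1-\eta_i)=\prod_{i\ge j}(1-\eta_i)-\prod_{i\ge j-1}(1-\eta_i),
\]
the sum over $j$ telescopes, and
\begin{equation}\label{eq-partition}
\sum_Q\chi_Q=1,\qquad\sum_Q\nabla\chi_Q=0\qquad\text{a.e.\ on }X.
\end{equation}
In the same way, $\sum_{0\le j\le i}\eta_{j-1}\prod_{j\le l<i}(1-\eta_l)=1$ for each $i\ge0$. The product rule therefore gives
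\begin{equation}\label{eq-gradchi}
\sum_Q|\nabla\chi_Q|\lesssim\sum_{j\ge-1}2^j\one_{Y_j}.
\end{equation}

Set
\[
b_Q=\sqrt n\,\chi_QH+U|\nabla\chi_Q|,\qquad a_{Q,k}=\chi_Q\dv u_k+u_k\cdot\nabla\chi_Q.
\]
Property (i) follows from \eqref{eq-Hardy}--\eqref{eq-gradchi}. If $\eta_i(x)=1$, then $\nabla\eta_i(x)=0$. Hence $b_Q(x)\ne0$ with $Q\in\mathcal D_j$ forces $x\in2Q$ and $\eta_i(x)<1$ for all $i\ge j$. This proves (ii), and shows that $b_Q=0$ when $Q$ is bad.

Outside $X$ we have $u_k=0$ and $\nabla u_k=0$ a.e. Thus \eqref{eq-partition} gives $\sum_Qa_{Q,k}=\dv u_k$ a.e. The support condition and the bound $|a_{Q,k}|\le b_Q$ are clear. For the cancellation, let $\chi_Q^m$ be the smooth function obtained by stopping the product at $i=m$. Then $\int\dv(\chi_Q^mu_k)=0$. The integrands converge a.e.\ to $a_{Q,k}$ as $m\to\infty$. They are supported in $2Q$, and by \eqref{eq-Hardy} they are bounded by $CH$. Hence $\int a_{Q,k}=0$.
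\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-trunc}]
The function $\psi_N(t)=t-T_Nt$ is $1$-Lipschitz, and $\psi_N\to0$ pointwise. Since $\pi$ is in $L^q$ on the support of $u_k$ and $H\in L^p$, we may integrate the decomposition of Lemma \ref{lem-atoms} term by term against $\psi_N(\pi)$. By the cancellation of the atoms,
\begin{align*}
\Big|\int\psi_N(\pi)\dv u_k\Big|
&=\Big|\sum_Q\int\big(\psi_N(\pi)-\psi_N(\gamma_Q)\big)a_{Q,k}\Big|\\
&\le\sum_Q\int|\psi_N(\pi)-\psi_N(\gamma_Q)|\,b_Q.
\end{align*}
The last expression does not depend on $k$. Its integrands tend to zero pointwise and are bounded by $|\pi-\gamma_Q|b_Q$. By Lemmas \ref{lem-majorant} and \ref{lem-atoms},
\[
\sum_Q\int|\pi-\gamma_Q|\,b_Q\lesssim\int WH<\infty.
\]
The proposition follows by dominated convergence.
\end{proof}

\subsection{Proof of main results}

We use de Rham's theorem in the following form, which is \cite[Lemma II.2.2.1]{So} applied to each component of $\Om$: if $\mathcal L\in W^{-1,q}(\Om)=(W^{1,p}_0(\Om))^*$ vanishes on $C^\infty_{c,\sigma}(\Om)$, then $\mathcal L=\nabla\pi$ in $\Om$ for some $\pi\in L^q_{\rm loc}(\Om)$.

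\begin{proof}[Proof of Theorem \ref{main2}]
(i) The condition is clearly necessary. Conversely, suppose that $u_k\to u$ in $W^{1,p}$ and $\|\dv u_k\|_{L^1}\to0$. Passing to a subsequence, we may assume that $\sum_k\|u_k-u_{k-1}\|_{W^{1,p}}<\infty$, with $u_0=0$. By the Hahn--Banach theorem, it suffices to show that $\mathcal L(u)=0$ for every $\mathcal L\in W^{-1,q}(\Om)$ which vanishes on $C^\infty_{c,\sigma}(\Om)$.

Such a functional has the form $G^0+\dv G^1$ with $G^0,G^1\in L^q$, and it equals $\nabla\pi$ for some $\pi\in L^q_{\rm loc}(\Om)$. For every $N$,
\[
|\mathcal L(u_k)|=\Big|\int_\Om\pi\dv u_k\Big|\le N\|\dv u_k\|_{L^1}+\sup_m\Big|\int_\Om(\pi-T_N\pi)\dv u_m\Big|.
\]
Let $k\to\infty$ and then $N\to\infty$. Proposition \ref{prop-trunc} gives $\mathcal L(u)=0$.

(ii) Let $\zeta\in C_c^\infty(B(0,2))$ equal $1$ on $B(0,1)$, and put $\zeta_R=\zeta(\cdot/R)$. Then $\zeta_Ru\to u$ in $W^{1,p}$. By \eqref{eq-flux}, there are $R_k\to\infty$ such that
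\[
\|\dv(\zeta_{R_k}u)\|_{L^1}=\|u\cdot\nabla\zeta_{R_k}\|_{L^1}\to0.
\]
Choose $v_k\in C_c^\infty(\Om;\Rn)$ so close to $u$ in $W^{1,p}$ that $\zeta_{R_k}(v_k-u)$ has norm at most $1/k$ in both $W^{1,p}$ and $W^{1,1}$. This is possible because $\zeta_{R_k}$ has compact support. Then $u_k=\zeta_{R_k}v_k$ satisfies the condition in (i).

(iii) If $p\le n/(n-1)$, then $q\ge n$, and H\"older's inequality gives
\[
\frac1R\int_{R<|x|<2R}|u|\lesssim R^{n/q-1}\|u\|_{L^p(\{|x|>R\})}\to0.
\]
So (ii) applies to every $u\in\widehat V^p(\Om)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
If $|\Om|<\infty$, then every $u\in\widehat V^p(\Om)$ is integrable. Hence \eqref{eq-flux} holds, and Theorem \ref{main2}(ii) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Poincar\'e's inequality holds in $W^{1,2}_0(\Om)$ because $|\Om|<\infty$. So there is $u\in V^2(\Om)$ with $\int\nabla u:\nabla v=f(v)$ for all $v\in V^2(\Om)$. De Rham's theorem, applied to $f+\Delta u$, provides the pressure.

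If $u\in\widehat V^2(\Om)$ is the difference of two solutions, then $\int\nabla u:\nabla v=0$ for all $v\in C^\infty_{c,\sigma}(\Om)$. By Theorem \ref{main1} this extends to $v=u$. Thus $\nabla u=0$, and so $u=0$.
\end{proof}

\end{document}
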